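\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\mbA}{\mathbb{A}}\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbE}{\mathbb{E}}\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbP}{\mathbb{P}}\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbV}{\mathbb{V}}\newcommand{\mbX}{\mathbb{X}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcA}{\mathcal{A}}\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcM}{\mathcal{M}}\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcO}{\mathcal{O}}\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcY}{\mathcal{Y}}\newcommand{\mcZ}{\mathcal{Z}}
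\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\End}{\operatorname{End}}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}
\newcommand{\Lie}{\operatorname{Lie}}\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\vol}{\operatorname{vol}}
\newcommand{\red}{\mathrm{red}}\newcommand{\perf}{\mathrm{perf}}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
\newcommand{\lr}{\longrightarrow}
\newcommand{\sF}{\mathsf{F}}\newcommand{\sV}{\mathsf{V}}

\begin{document}

\title[Poisson summation on Rapoport--Zink spaces]{Poisson summation on Rapoport--Zink spaces and local modularity of special cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Kudla--Rapoport cycles are locally modular on the reduced locus of a supersingular unitary Rapoport--Zink space: the Fourier transform of the $\mcZ$-cycles is an explicit multiple of the $\mcY$-cycles. The identity holds modulo rational equivalence, for every signature, every genus and every polarization. The base is any $p$-adic field, $p=2$ included, and the quadratic extension is unramified. We deduce it from a summation formula for families of $p$-divisible groups without polarization. The main point is that special cycles are the zero loci of sections of a smooth unipotent group scheme.
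\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this article is to prove the local modularity of special cycles on unitary Rapoport--Zink spaces in arbitrary signature and at arbitrary parahoric level. We begin with the role that this property plays in arithmetic intersection theory.

\medskip
Kudla and Rapoport \cite{KR} attach a cycle $\mcZ(x)$ on a unitary Rapoport--Zink space to every vector $x$ of a $p$-adic hermitian space $\mbV$. A recurring task is to identify an intersection number involving $\mcZ(x)$ with an analytic quantity, such as the derivative of a local density or of an orbital integral. The analytic quantity comes from the Weil representation, so its behavior under the Fourier transform in $x$ is known. The corresponding statement on the geometric side is called \emph{modularity}, and it is usually the hard part of the comparison.

W.~Zhang's proof of the arithmetic fundamental lemma \cite{WZ}, and its extension in \cite{MZ}, take this input from the modularity of special divisors on the generic fiber of a Shimura variety. At a place of bad reduction, the generic fiber says nothing about the vertical components. In his work on arithmetic transfer, Z.~Zhang \cite{ZZ} therefore adds a local statement, which he proves by computing the intersection numbers with certain ``very special'' curves. Luo--Mihatsch--Zhang \cite{LMZ} carry this method over to all $p$-adic fields with $p$ odd. Earlier, Li--Zhang \cite{LZ} had discovered local modularity at self-dual level and made it the basis of their proof of the Kudla--Rapoport conjecture. They establish it through the Tate conjecture for certain Deligne--Lusztig varieties and a calculation with Deligne--Lusztig cycles. A variant for ramified quadratic extensions is used in \cite{HLSY}.

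\medskip
These results concern signature $(n-1,1)$, where special cycles are divisors and the reduced locus has a Bruhat--Tits stratification. In general signature neither tool is available. Special cycles then have to be taken in a virtual sense, as in the work of Madapusi \cite{Mad} at hyperspecial level, and one has no list of generators for the algebraic cycles on the reduced locus. Our proof does not need such a list.

\subsection{Overview of results}

Let $k=\overline{\mbF}_p$. For a $k$-scheme $S$ of finite type, $A^j(S)$ denotes motivic cohomology of bidegree $(2j,j)$ with complex coefficients. If $S$ is smooth, this is the Chow group $\mathrm{CH}^j(S)\otimes\mbC$.

\medskip\noindent (R1) On a reduced base over which the isogeny class is constant, the special cycles are the zero loci of sections of one smooth group scheme (Proposition \ref{prop:smooth}). This defines their virtual classes in $A^*(S)$ at every level, without any flatness assumption on the moduli space.

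\medskip\noindent (R2) These classes satisfy a Poisson summation formula (Theorem \ref{thm:poisson}).

\medskip\noindent (R3) In the unitary case, the formula gives local modularity (Theorem \ref{thm:unitary}) and determines how the generating series of special cycles on the supersingular locus transforms at $p$ (Corollary \ref{cor:global}).

\subsection{The summation formula}\label{ss:intro_poisson}

Let $F$ be a finite product of finite extensions of $\mbQ_p$, with maximal order $O$. Fix a $p$-divisible group $\mbE$ over $k$ with an $O$-action such that the Dieudonn\'e module of $\mbE$ is free of rank one over $O\otimes W(k)$ and $\Lie\mbE$ is projective over $O\otimes k$. Put
\[
\mbX=\mbE^n,\qquad \mbV=\Hom^0_O(\mbE,\mbX)=F^n,\qquad \mbV^*=\Hom^0_O(\mbX,\mbE).
\]
Composition is a perfect pairing $\mbV\times\mbV^*\to\End^0_O(\mbE)=F$.

\begin{defn}\label{def:family}
A \emph{family} over a $k$-scheme $S$ of finite type is a $p$-divisible group $X/S$ with an $O$-action and an $O$-linear quasi-isogeny $\rho\colon\mbX_S\dashrightarrow X$. For $x\in\mbV$ and $y\in\mbV^*$, we let $\mcZ(x)$ and $\mcZ^*(y)$ be the closed subschemes of $S$ on which $\rho x\colon\mbE\dashrightarrow X$, respectively $y\rho^{-1}\colon X\dashrightarrow\mbE$, is a homomorphism.
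\end{defn}

We impose no signature condition. Assume that $S$ is connected, and let $d$ be the rank of the vector bundle $\Hom_O(\Fil\mbE,\Lie X)$, where $\Fil$ denotes the Hodge filtration. By (R1) there are classes $[\mcZ(x)],[\mcZ^*(y)]\in A^d(S)$, and they are Schwartz functions of $x$ and $y$. Fix a Haar measure $dx$ on $\mbV$ and an additive character $\psi_F$ of $F$ with conductor $O$. Put
\[
\vol(X)=\vol(O^n,dx)\cdot\deg(\rho).
\]

\begin{thm}\label{thm:poisson}
For every family $X$ over a connected scheme $S$ and every $y\in\mbV^*$,
\begin{equation}\label{eq:poisson}
\int_{\mbV}[\mcZ(x)]\,\psi_F(y\circ x)\,dx\ =\ (-1)^d\vol(X)\,[\mcZ^*(y)]\qquad\text{in }A^d(S).
\end{equation}
\end{thm}

For $X=\mbX_S$ we have $d=0$, and \eqref{eq:poisson} computes the Fourier transform of the characteristic function of a lattice.

The proof goes as follows. The cycles $\mcZ(x)$ and $\mcZ^*(y)$ are cut out by sections of smooth group schemes $U$ and $U^*$ of relative dimension $d$. The left hand side of \eqref{eq:poisson} turns out to be the pullback along $y$ of a single class in $A^d(U^*)$. This class vanishes outside the zero section, for the same reason that a non-trivial Artin--Schreier sheaf on $\mbA^1$ has no cohomology. By purity, it is a multiple of the class of the zero section. The constant is then computed on a product of projective lines.

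The view of modularity as a sheaf-theoretic Fourier duality is due to Feng--Yun--Zhang \cite{FYZ}, who developed it for shtukas over function fields; see Feng--Khan \cite{FK} for Chow groups. We borrow this idea, but do not use their results. The pairing between $U$ and $U^*$ is an instance of Serre duality for perfect unipotent groups \cite{Beg}. Homomorphism schemes of truncated $p$-divisible groups over a field were studied by Gabber--Vasiu \cite{GV}.

\subsection{Local modularity}\label{ss:intro_unitary}

Now let $F_0$ be a finite product of $p$-adic fields and assume that $O=O_F$ is an \'etale quadratic $O_{F_0}$-algebra. All polarizations are understood to induce the conjugation of $F/F_0$. Fix a principal polarization $\lambda_\mbE$ of $\mbE$ and a quasi-polarization $\lambda_\mbX$ of $\mbX$. Then $\mbV$ is a hermitian space with form $(x,y)=\lambda_\mbE^{-1}y^\vee\lambda_\mbX x$.

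A family $X$ inherits a quasi-polarization $\lambda$ with $\rho^*\lambda=\lambda_\mbX$. The dual $X^\vee$, with the conjugate action and the quasi-isogeny $\lambda\rho$, is again a family, and we write $\mcY(y)$ for its special cycles. For $\underline x\in\mbV^r$ put $[\mcZ(\underline x)]=\prod_i[\mcZ(x_i)]$, and likewise for $\mcY$. Let $\psi$ be an additive character of $F_0$ with conductor $O_{F_0}$, let $\psi_F=\psi\circ\tr_{F/F_0}$, and give $\mbV$ the self-dual measure.

\begin{thm}\label{thm:unitary}
For every family $X$ over a connected scheme $S$, every $r\geq1$ and every $\underline y\in\mbV^r$,
\[
\int_{\mbV^r}[\mcZ(\underline x)]\ \psi_F\Big(\sum_i(x_i,y_i)\Big)\,d\underline x\ =\ (-1)^{rd}\,(\deg\lambda)^{-r/2}\,[\mcY(\underline y)]\qquad\text{in }A^{rd}(S).
\]
\end{thm}

Nothing is assumed about the signature, the kernel of $\lambda$, the prime $p$, or the ramification of $F_0$. So the theorem applies to every variety that maps to a unitary Rapoport--Zink space with framing object $\mbX$ and to each member of the universal isogeny chain. For the spaces $\mcN^{[t]}_{(n-1,1)}$ that occur in arithmetic transfer, it extends the local modularity of \cite{ZZ} from very special curves to all vertical cycles (Corollary \ref{cor:strict}).

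\subsection{Further applications and limitations}

If $\lambda$ is principal, then $\underline x\mapsto[\mcZ(\underline x)]$ is a spherical vector in the Weil representation of $\mathrm U(r,r)$ (Corollary \ref{cor:spherical}). We also obtain a moving lemma: every product of special classes is a linear combination of products that come from unimodular hermitian lattices (Corollary \ref{cor:moving}).

Our results are about the supersingular part of the special fiber. We do not prove Kudla's modularity conjecture for the Chow groups of the generic fiber in general signature, and we do not obtain new arithmetic transfer identities. Horizontal cycles and ramified extensions $F/F_0$ are not treated.

\subsection{Structure of the article}

Section \ref{s:coh} contains the facts about motivic cohomology that we use, together with a vanishing lemma. We construct $U$ and $U^*$ in \S\ref{s:hom} and prove Theorem \ref{thm:poisson} in \S\ref{s:poisson}. The applications to Rapoport--Zink spaces are in \S\ref{s:RZ} and those to Shimura varieties in \S\ref{s:global}.

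\section{Cycle classes on smooth group schemes}\label{s:coh}

Schemes in this section are separated and of finite type over $k$. Let $\mathrm{DM}(S)$ be the category of Beilinson motives of Cisinski--D\'eglise \cite[\S\S14--15]{CD}, and put
\[
A^j(S)=\Hom_{\mathrm{DM}(S)}(\mathbf 1,\mathbf 1(j)[2j])\otimes_\mbQ\mbC.
\]
We use the following standard properties from \cite{CD}.

\medskip\noindent (M1) $A^*(S)$ is a commutative graded ring with Chern classes. It is contravariant in $S$ and depends only on $S_\red$. If $S$ is smooth, it is $\mathrm{CH}^*(S)\otimes\mbC$. If $S$ is connected, then $A^0(S)=\mbC$; this follows from the smooth case by $h$-descent.

\medskip\noindent (M2) \emph{Purity.} Let $U\to S$ be smooth of relative dimension $d$ with a section $e$. The cohomology of $U$ with supports in $e(S)$ in bidegree $(2d,d)$ is a free $A^0(S)$-module on the Thom class. The Thom class is compatible with base change, products and \'etale maps. We write $[e]$ for its image in $A^d(U)$. In particular, the kernel of $A^d(U)\to A^d(U\setminus e(S))$ is $A^0(S)\cdot[e]$.

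\medskip\noindent (M3) A smooth $S$-scheme $U$ has a motive $M_S(U)$, compatible with base change, such that $A^j(U)=\Hom(M_S(U),\mathbf 1(j)[2j])\otimes\mbC$. The motive of an affine space is $\mathbf 1$. An object of $\mathrm{DM}(S)$ is zero if its pullback to every geometric point is zero.

\begin{lem}\label{lem:vanishing}
Let $G\to T$ be a smooth commutative group scheme whose geometric fibers $G_t$ have unipotent identity components $G_t^0$. Let $B$ be a finite abelian group, let $b\mapsto g_b$ be a homomorphism $B\to G(T)$, and let $\chi$ be a character of $B$. Assume that for every geometric point $t$ there is a $b\in B$ with $g_b(t)\in G_t^0$ and $\chi(b)\neq1$. Then
\[
\sum_{b\in B}\chi(b)\,g_b^*\alpha=0\qquad\text{for all }\alpha\in A^*(G).
\]
\end{lem}

\begin{proof}
The group $B$ acts on $G$ by translation. So $\epsilon=|B|^{-1}\sum_b\chi(b)\,b$ is an idempotent endomorphism of $M_T(G)\otimes\mbQ(\chi)$. The connected components of a geometric fiber $G_t$ are affine spaces, hence $G_t\to\pi_0(G_t)$ induces a $B$-equivariant isomorphism of motives. By assumption, some $b$ with $\chi(b)\neq1$ acts trivially on $\pi_0(G_t)$. The image of $\epsilon$ therefore vanishes at $t$, and $\epsilon=0$ by (M3). Thus $\sum_b\chi(b)\,b^*\alpha=0$ in $A^*(G)$. Now pull back along the zero section.
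\end{proof}

\section{Homomorphism schemes}\label{s:hom}

We use the notation of \S\ref{ss:intro_poisson}. Let $X$ be a family over $S$. By (M1), we may and do assume that $S$ is reduced. For $m\geq1$, consider the affine group schemes of finite type
\[
H_m=\uHom_O(\mbE[p^m],X[p^m]),\qquad H_m^*=\uHom_O(X[p^m],\mbE[p^m])
\]
over $S$. We suppress $\rho$ from the notation. If $p^mx$ is a homomorphism $\mbE\to X$, then its restriction to $\mbE[p^m]$ is a section $s_x\in H_m(S)$. Since $x$ is a homomorphism if and only if $p^mx$ kills $\mbE[p^m]$, we have an equality of closed subschemes
\begin{equation}\label{eq:zero_locus}
\mcZ(x)=s_x^{-1}(0).
\end{equation}
In the same way, $\mcZ^*(y)=s_y^{-1}(0)$ for a section $s_y\in H_m^*(S)$. The natural monomorphisms $H_m\to H_{m+1}$ and $H^*_m\to H^*_{m+1}$ respect these sections.

\subsection{Reduction to an unramified field}\label{ss:reduction}

All objects decompose according to the factors of $F$. Both sides of \eqref{eq:poisson} will be multiplicative for this decomposition, so we may assume that $F$ is a field.

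Let $F^u\subseteq F$ be the maximal unramified subfield, $O^u$ its ring of integers and $f$ its degree. The action of $O^u$ grades every covariant Dieudonn\'e module by $\mbZ/f$, in such a way that the Frobenius $\sF$ has degree $1$ and the Verschiebung $\sV$ has degree $-1$. Let $\Phi\subseteq\mbZ/f$ be the set of degrees that occur in $\Lie\mbE$. Because $\Lie\mbE$ is projective, Lang's theorem gives generators $e_i$ of the graded pieces of the Dieudonn\'e module of $\mbE$ with
\begin{equation}\label{eq:E}
\sV e_{i+1}=pe_i\quad(i\in\Phi),\qquad\sV e_{i+1}=e_i\quad(i\notin\Phi).
\end{equation}
Hence $\mbE=O\otimes_{O^u}\mbE^u$, where $\mbE^u$ is given by the same formulas.

Fix an injective character $\psi_0$ of $\mbQ_p/\mbZ_p$. Then $\psi_F=\psi_0(\tr_{F/\mbQ_p}(\delta\,\cdot))$ for a generator $\delta$ of the inverse different. Restriction to $\mbE^u$ identifies $\Hom_O(\mbE,-)$ with $\Hom_{O^u}(\mbE^u,-)$. Composition with $\tr_{F/F^u}(\delta\,\cdot)\colon\mbE\to\mbE^u$ identifies $\Hom_O(-,\mbE)$ with $\Hom_{O^u}(-,\mbE^u)$. The same holds for truncations. So passing from $(F,\mbE,n)$ to $(F^u,\mbE^u,n[F:F^u])$ does not change $H_m$, $H_m^*$, their sections, the integer $d$, the volume, or the kernel of the Fourier transform.

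\emph{For the proofs in \S\S\ref{s:hom}--\ref{s:poisson}, we therefore assume that $F$ is an unramified field and that $\psi_F=\psi_0\circ\tr_{F/\mbQ_p}$.} This reduction is possible because we allow all signatures.

\subsection{Lie algebras}

Let $S$ be connected. Define vector bundles
\[
N=\Hom_O(\Fil\mbE,\Lie X)\cong\bigoplus_{i\notin\Phi}(\Lie X)_i,\qquad
N^*=\Hom_O(\Fil X,\Lie\mbE)\cong\bigoplus_{j\in\Phi}(\Fil X)_j^\vee.
\]
Let $a_i$ be the rank of $(\Lie X)_i$ for $i\notin\Phi$, and let $a_j$ be the rank of $(\Fil X)_j$ for $j\in\Phi$. Since $\dim X=\dim\mbX=n|\Phi|$, we have
\begin{equation}\label{eq:ranks}
\sum_{i\notin\Phi}a_i=\sum_{j\in\Phi}a_j=d.
\end{equation}

\begin{lem}\label{lem:lie}
The conormal sheaves of the zero sections of $H_m$ and $H_m^*$ are the duals of $N$ and $N^*$.
\end{lem}

\begin{proof}
Let $G$ be a finite locally free commutative group scheme and $Y$ a $p$-divisible group over a ring $R$ in which $p$ is nilpotent. Let $J$ be an $R$-module. A homomorphism $G\to Y$ over $R\oplus J$ that vanishes over $R$ is the same as a homomorphism from $G$ to the additive functor defined by $\Lie Y\otimes J$. By \cite[IV, 1.3]{Mes}, these form the module $\Hom_R(\omega_{G^\vee},\Lie Y\otimes J)$. If $G=Y'[p^m]$ and $p^mR=0$, then $\omega_{G^\vee}=\Fil Y'$. Apply this to $(Y',Y)=(\mbE,X)$ and $(X,\mbE)$, and take $O$-linear elements.
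\end{proof}

\subsection{Points over perfect rings}

Over a perfect $k$-algebra $R$, both $p$-divisible groups and their truncations are classified by Dieudonn\'e modules \cite[\S6]{Lau}. We write $W=W(R)$, with Frobenius $\sigma$, and $\Lambda_W=\Lambda\otimes_{\mbZ_p}W$ for a $\mbZ_p$-module $\Lambda$. Put $\tau=1\otimes\sigma$ on $\Lambda_W$. The pairing $\langle x,y\rangle=\tr_{F/\mbQ_p}(y\circ x)$ extends to a $W$-bilinear pairing of $\mbV_W$ and $\mbV^*_W$ with $\langle\tau u,\tau w\rangle=\sigma\langle u,w\rangle$. We denote dual lattices by $\perp$.

Let $\Spec R\to S$ be a morphism. The $e_i$ identify the Dieudonn\'e module of $\mbE$ with $O_W$, and $\rho$ identifies that of $X$ with a graded lattice $M\subset\mbV_W$. By \eqref{eq:E}, in degree $i$ we have $\tau=\sF$ if $i\in\Phi$ and $\tau=\sV^{-1}$ if $i\notin\Phi$. Hence
\begin{equation}\label{eq:chain}
\begin{aligned}
pM_{i+1}&\subseteq\tau M_i\subseteq M_{i+1}&&(i\in\Phi),\\
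M_{i+1}&\subseteq\tau M_i\subseteq p^{-1}M_{i+1}&&(i\notin\Phi).
\end{aligned}
\end{equation}
In both cases, the larger of $\tau M_i$ and $M_{i+1}$ modulo the smaller is projective of rank $a_i$ over $R$. So $M^+=M+\tau M$ is a finite projective $W$-module whose formation commutes with base change, and $M^+/M$ is projective of rank $d$ over $R$.

\begin{lem}\label{lem:points}
There are functorial isomorphisms
\begin{align*}
H_m(R)&=\{u\in p^{-m}M/M\ :\ \tau u-u\in M^+\},\\
H_m^*(R)&=\{w\in p^{-m}M^\perp/M^\perp\ :\ \tau w-w\in M^\perp+\tau M^\perp\}.
\end{align*}
They send $s_x$ and $s_y$ to the classes of $x$ and $y$.
\end{lem}

\begin{proof}
A point of $H_m(R)$ is a tuple of elements $u_i\in p^{-m}M_i/M_i$ such that $e_i\mapsto u_i$ commutes with $\sF$ and $\sV$. For $i\in\Phi$, the condition for $\sF$ reads $\tau u_i-u_{i+1}\in M_{i+1}$, and by \eqref{eq:chain} it implies the condition for $\sV$. For $i\notin\Phi$, the condition for $\sV$ reads $\tau u_i-u_{i+1}\in\tau M_i$, and it implies the condition for $\sF$. In either case, the lattice that occurs is $M^+_{i+1}$.

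A point of $H_m^*(R)$ is a tuple of linear forms $w_i\colon M_i\to p^{-m}W/W$ that commutes with $\sF$ and $\sV$. In the same way, the conditions reduce to $\tau w_i-w_{i+1}\in(\tau M_i)^\perp$ for $i\in\Phi$ and $\tau w_i-w_{i+1}\in M_{i+1}^\perp$ for $i\notin\Phi$. Again this is the larger of the two lattices. The last assertion is clear.
\end{proof}

Since $S$ is quasi-compact, there are $O$-lattices $\Lambda^-\subseteq\Lambda^+\subset\mbV$ such that
\begin{equation}\label{eq:sandwich}
\Lambda^-_W\subseteq M\subseteq\Lambda^+_W
\end{equation}
at all points with values in perfect rings. Then also $M^+\subseteq\Lambda^+_W$. Choose $m\geq1$ with $p^m\Lambda^+\subseteq\Lambda^-$, and put $\Gamma=\Lambda^+/\Lambda^-$.

For $u\in H_m(R)$, the class of $u$ modulo $\Lambda^+_W$ is fixed by $\tau$. This gives a homomorphism from the perfection $H_m^\perf$ to the constant group $p^{-m}\Lambda^+/\Lambda^+$. Its kernel defines an open and closed subgroup scheme $U\subseteq H_m$. In the same way we get $U^*\subseteq H_m^*$. Their points over perfect rings are
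\begin{equation}\label{eq:U}
\begin{aligned}
U(R)&=\{u\in\Lambda^+_W/M\ :\ \tau u-u\in M^+\},\\
U^*(R)&=\{w\in(\Lambda^-)^\perp_W/M^\perp\ :\ \tau w-w\in M^\perp+\tau M^\perp\}.
\end{aligned}
\end{equation}

\begin{prop}\label{prop:smooth}
The group schemes $U$ and $U^*$ are smooth of relative dimension $d$ over $S$, with Lie algebras $N$ and $N^*$.
\end{prop}

\begin{proof}
We treat $U$; for $U^*$, replace $M$ by $M^\perp$ and use \eqref{eq:ranks}. The functor $R\mapsto\Gamma_W$ is a connected perfect algebraic group. Its Lang map $L=\tau-1$ is finite \'etale and surjective, with kernel $\Gamma$. At a geometric point of $S$, the perfection of the fiber of $U$ is
\[
L^{-1}(M^+/\Lambda^-_W)\,\big/\,(M/\Lambda^-_W).
\]
Its dimension is the length of $M^+/M$, which is $d$. By Lemma \ref{lem:lie}, this is also the dimension of the Lie algebra. So all fibers of $U$ are smooth.

Next, the functor $R\mapsto M^+/p^mM^+$ is Zariski locally a perfect affine space over $S^\perf$. It maps to $\Gamma_W$. Let $Q$ be its pullback along $L$. Then $Q\to S$ is universally open, and by \eqref{eq:U} it factors through a surjection $Q\to U$. Hence $U\to S$ is universally open. A universally open morphism of finite type with geometrically reduced fibers over a reduced noetherian scheme is flat \cite[15.2.3]{EGA}. So $U\to S$ is smooth.
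\end{proof}

\subsection{Special classes}

If $x\in\Lambda^+$, then $p^mx$ is a homomorphism at every point of $S$. The locus where this holds is a closed subscheme \cite[Proposition 2.9]{RZ} and $S$ is reduced, so $s_x$ is defined. We obtain a homomorphism $\Gamma\to U(S)$, $x\mapsto s_x$. Likewise, $s_y\in U^*(S)$ for $y\in(\Lambda^-)^\perp$.

\begin{defn}\label{def:classes}
We put $[\mcZ(x)]=s_x^*[0]$ and $[\mcZ^*(y)]=s_y^*[0]$ in $A^d(S)$.
\end{defn}

Enlarging $\Lambda^+$ and $m$ or shrinking $\Lambda^-$ replaces $U$ and $U^*$ by groups that contain them as open subgroups. So the classes are independent of these choices and are defined for all $x$ and $y$. They commute with pullback in $S$ and are multiplicative for products of families. By \eqref{eq:zero_locus}, they come from classes with supports in $\mcZ(x)$ and $\mcZ^*(y)$. In particular, $x\mapsto[\mcZ(x)]$ is supported on $\Lambda^+$ and invariant under $\Lambda^-$, and $y\mapsto[\mcZ^*(y)]$ is supported on $(\Lambda^-)^\perp$. If $\mcZ(x)=S$, then $[\mcZ(x)]=c_d(N)$. Similarly, $[\mcZ^*(0)]=c_d(N^*)$.

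The next statement shows that Definition \ref{def:classes} agrees with ordinary intersection theory whenever the latter applies.

\begin{prop}\label{prop:gysin}
Let $\mcM$ be a Rapoport--Zink space with framing object $\mbX$. Let $\mcZ_\mcM(x)\subseteq\mcM$ be the locus where $x$ lifts to a homomorphism from the canonical lift $\mcE$ of $\mbE$ to the universal object. Assume that it is regularly immersed of codimension $d$. Then for every smooth variety $S\to\mcM$, the class $[\mcZ(x)]\in\mathrm{CH}^d(S)\otimes\mbC$ is the intersection product of $\mcZ_\mcM(x)$ with $S$.
\end{prop}

\begin{proof}
Let $I$ be the ideal of $\mcZ_\mcM(x)$. For $m$ large, both \eqref{eq:zero_locus} and Lemma \ref{lem:lie} hold on any given quasi-compact subscheme of $\mcM$, with $\mcE$ in place of $\mbE$. They give a surjection $N^\vee\to I/I^2$ over $\mcZ(x)\subseteq S$, which is an isomorphism because both sides are locally free of rank $d$. So both classes arise by intersecting the normal cone of $\mcZ(x)$ in $S$, embedded into $N$ by this map, with the zero section \cite[\S6.1]{Ful}.
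\end{proof}

\section{The summation formula}\label{s:poisson}

We keep the notation of \S\ref{s:hom} and write $\wh\mcZ(y)$ for the left hand side of \eqref{eq:poisson}. We first prove the formula up to a constant.

\begin{prop}\label{prop:constant}
Let $X$ be a family over a connected scheme $S$. There is a $c\in\mbC$ such that $\wh\mcZ(y)=c\,[\mcZ^*(y)]$ for all $y\in\mbV^*$.
\end{prop}

\subsection{A universal extension}

\begin{lem}\label{lem:representative}
Let $R$ be perfect. Every point of $U^*(R)$ has a representative $w\in(\Lambda^-)_W^\perp$ with
\begin{equation}\label{eq:normalized}
\tau w-w\in\tau M^\perp,
\end{equation}
and this representative is unique modulo $(M^+)^\perp$.
\end{lem}

\begin{proof}
Take any representative $w$ and write $\tau w-w=a+\tau b$ with $a,b\in M^\perp$. Then $w+a$ satisfies \eqref{eq:normalized}. If $w\in M^\perp$ satisfies \eqref{eq:normalized}, then $w\in M^\perp\cap\tau M^\perp=(M^+)^\perp$.
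\end{proof}

\begin{construction}\label{con:extension}
Put $C=p^{-m}\mbZ/\mbZ$. Let $R$ be perfect. Consider a point of $(U\times_SU^*)(R)$, represented by $u\in\Lambda^+_W$ and by an element $w$ that satisfies \eqref{eq:normalized}. The solutions of
\begin{equation}\label{eq:ASW}
\sigma(t)-t=\langle\tau u-u,w\rangle,\qquad t\in p^{-m}W/W,
\end{equation}
form an \'etale $C$-torsor over $\Spec R$. For $v\in M$, condition \eqref{eq:normalized} gives $\langle\tau v,\tau w-w\rangle\in W$, and so
\[
\sigma\langle v,w\rangle-\langle v,w\rangle\equiv\langle\tau v-v,w\rangle\pmod W.
\]
Hence the rule
\begin{equation}\label{eq:glue}
(u,t)\sim(u+v,\ t+\langle v,w\rangle),\qquad v\in M,
\end{equation}
identifies the torsors for different choices of $u$, and these identifications are transitive. Neither \eqref{eq:ASW} nor \eqref{eq:glue} changes if $w$ is modified by an element of $(M^+)^\perp$. We thus obtain a $C$-torsor over $(U\times_SU^*)^\perf$. Addition of pairs $(u,t)$ makes it a commutative group over $(U^*)^\perf$. Every $(x,a)\in\Gamma\times C$ is a solution of \eqref{eq:ASW} for all $w$, and so defines a section.

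Perfection does not change the \'etale site. Therefore these data descend to an extension of smooth commutative group schemes over $U^*$,
\[
0\lr C\lr\wt U\lr U\times_SU^*\lr0,
\]
and to a homomorphism $\Gamma\times C\to\wt U(U^*)$, $(x,a)\mapsto g_{x,a}$, such that $g_{x,a}$ lifts $s_x$. The fibers of $\wt U$ are affine and killed by $p^m$, so their identity components are unipotent.
\end{construction}

\begin{lem}\label{lem:split}
Let $y\in(\Lambda^-)^\perp$. The pullback of $\wt U$ along $s_y\colon S\to U^*$ is isomorphic to $U\times C$, in such a way that $g_{x,a}$ becomes $(s_x,\,a-\langle x,y\rangle)$.
\end{lem}

\begin{proof}
Since $\tau y=y$, the representative $w=y$ satisfies \eqref{eq:normalized}, and $t=\langle u,y\rangle$ solves \eqref{eq:ASW}. The map $(u,t)\mapsto(u,t-\langle u,y\rangle)$ is compatible with \eqref{eq:glue} and gives the isomorphism.
\end{proof}

\begin{lem}\label{lem:connected}
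Let $w$ be a geometric point of $U^*$ outside the zero section. There is an $x\in\Gamma$ such that $g_{x,1/p}(w)$ lies in the identity component of $\wt U_w$.
\end{lem}

\begin{proof}
We work with perfect algebraic groups over the algebraically closed field of definition of $w$. A $W$-module of finite length is such a group, and it is connected. Choose a representative $w$ as in Lemma \ref{lem:representative}. It does not lie in $M^\perp$, so the image of the $W$-linear map
\[
\langle\,\cdot\,,w\rangle\colon M^+/\Lambda^-_W\lr p^{-m}W/W
\]
is $p^{-j}W/W$ for some $j\geq1$. Consider
\begin{align*}
P'&=\{(z,t)\in M^+/\Lambda^-_W\times p^{-j}W/W\ :\ \sigma(t)-t=\langle z,w\rangle\},\\
P&=\{(u,t)\in\Gamma_W\times p^{-j}W/W\ :\ (\tau u-u,t)\in P'\}.
\end{align*}
The projection $P'\to p^{-j}W/W$ is surjective and its kernel is a $W$-module. Hence $P'$ is connected. It contains the point $(0,1/p)$. The map $P\to P'$ is an isogeny, so the identity component $P^0$ surjects onto $P'$. Thus $P^0$ contains a point $(x,1/p)$ with $\tau x=x$, that is, with $x\in\Gamma$. Its image under the natural homomorphism $P\to\wt U_w$ is $g_{x,1/p}(w)$.
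\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:constant}]
Let $[0]\in A^d(\wt U)$ be the class of the zero section of $\wt U\to U^*$, and define
\[
\kappa=\sum_{(x,a)\in\Gamma\times C}\psi_0(a)\,g_{x,a}^*[0]\ \in\ A^d(U^*).
\]
By Lemma \ref{lem:connected}, we may apply Lemma \ref{lem:vanishing} to the character $(x,a)\mapsto\psi_0(a)$ over the complement of the zero section of $U^*$. So $\kappa$ vanishes on this complement. By Proposition \ref{prop:smooth}, (M2) and the connectedness of $S$, it follows that $\kappa$ is $c'$ times the class of the zero section of $U^*$, for some $c'\in\mbC$.

Let $y\in(\Lambda^-)^\perp$ and pull back along $s_y$. By Lemma \ref{lem:split}, the term of $\kappa$ indexed by $(x,a)$ contributes $\psi_0(a)[\mcZ(x)]$ if $a=\langle x,y\rangle$, and zero otherwise. Hence
\[
\sum_{x\in\Gamma}\psi_0(\langle x,y\rangle)\,[\mcZ(x)]=c'\,[\mcZ^*(y)].
\]
This is the claim with $c=\vol(\Lambda^-)\,c'$. For $y\notin(\Lambda^-)^\perp$, both $\wh\mcZ(y)$ and $[\mcZ^*(y)]$ are zero.
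\end{proof}

\subsection{The constant}

\begin{lem}\label{lem:test}
Let $(a_i)_{i\in\mbZ/f}$ be non-negative integers that satisfy \eqref{eq:ranks}. There is a family $Y$ over $T=(\mbP^1)^d$, with $n=2d$ and with these invariants, such that
\[
[\mcZ^*(0)]\neq0\qquad\text{and}\qquad\wh\mcZ(0)=(-1)^d\vol(Y)\,[\mcZ^*(0)].
\]
\end{lem}

\begin{proof}
By taking products, we may assume that $d=1$. Then $a_i=a_j=1$ for one $i\notin\Phi$ and one $j\in\Phi$. Let $b\in\{1,\dots,f-1\}$ be congruent to $i-j$. Put $\Lambda=O^2$, and let $\Lambda_l$ be the graded pieces of $\Lambda_W$. Over the perfect projective line, let $\ell\subset p^{-1}\Lambda_{j+1}/\Lambda_{j+1}$ be the tautological line bundle. Define $M\supseteq\Lambda_W$ by
\[
M_{j+1+\nu}/\Lambda_{j+1+\nu}=\tau^\nu\ell\quad(0\leq\nu<b),\qquad M_l=\Lambda_l\quad\text{for all other }l.
\]
This lattice satisfies \eqref{eq:chain} with the required ranks, so it is the Dieudonn\'e module of a $p$-divisible group with a quasi-isogeny from $\mbE^2$. Rapoport--Zink spaces have reduced loci that are locally of finite type. So this object descends to a family $Y$ over some finite level $\mbP^1$ of the perfection.

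We have $\vol(Y)=p^b\vol(\Lambda)$. Since $M_j=\Lambda_j$, the cycle $\mcZ(x)$ is empty for $x\notin\Lambda$, and it is all of $\mbP^1$ for $x\in\Lambda$. Hence $\wh\mcZ(0)=\vol(\Lambda)\,c_1(N)$. On the perfection,
\[
N=M_i/\tau^{-1}M_{i+1}=\tau^{b-1}\ell,\qquad (N^*)^\vee=p\tau^{-1}M_{j+1}/pM_j\cong\tau^{-1}\ell.
\]
Applying $\tau$ multiplies degrees by $p$. So $c_1(N)=-p^b\,c_1(N^*)\neq0$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
Replacing a family $X$ by $X\times\mbE^s$ multiplies its special classes by the characteristic function of $O^s$. It does not change the $a_i$ or the validity of \eqref{eq:poisson}. Let $Y/T$ be the family of Lemma \ref{lem:test} with the same $a_i$ as $X$. Then $X\times\mbE^{2d}$ and $Y\times\mbE^n$ have the same height, and the graded pieces of their Lie algebras have the same ranks. So they define morphisms from $S$ and $T$ to one Rapoport--Zink space $\mcM$ of unramified EL type with framing object $\mbE^{n+2d}$.

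By Chen--Kisin--Viehmann \cite[Theorem 1.2]{CKV}, the group $\GL_{n+2d}(F)$ of self-quasi-isogenies of the framing object acts transitively on the connected components of $\mcM_\red$. Changing the framing of $Y\times\mbE^n$ multiplies $\wh\mcZ(0)$ and the volume by the same factor, so it preserves the conclusion of Lemma \ref{lem:test}. We may therefore assume that $S$ and $T$ map to the same connected component. Since $\mcM_\red$ is locally of finite type, they map to a connected subscheme $S'\subseteq\mcM_\red$ of finite type.

Apply Proposition \ref{prop:constant} to the universal family over $S'$, whose volume is constant. Pulling back to $T$ and taking $y=0$ shows that $c$ is $(-1)^d$ times this volume. Pulling back to $S$ gives \eqref{eq:poisson}.
\end{proof}

\section{Unitary Rapoport--Zink spaces}\label{s:RZ}

We return to the setting of \S\ref{ss:intro_unitary}. In particular, $F_0$ may be ramified over $\mbQ_p$.

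\begin{proof}[Proof of Theorem \ref{thm:unitary}]
Both sides factor over the $r$ variables, so let $r=1$. For $y\in\mbV$, put $y^*=\lambda_\mbE^{-1}y^\vee\lambda_\mbX\in\mbV^*$, so that $y^*\circ x=(x,y)$. Cartier duality and $\lambda_\mbE$ give an isomorphism of group schemes
\[
\uHom_O(\mbE[p^m],X^\vee[p^m])\cong\uHom_O(X[p^m],\mbE[p^m])
\]
that takes the section defined by $y$ to $s_{y^*}$. Hence $[\mcY(y)]=[\mcZ^*(y^*)]$.

Let $\Lambda=O^n$, with hermitian dual $\Lambda^\vee$. The generalized index $[\Lambda^\vee:\Lambda]$ equals $\deg\lambda_\mbX=\deg\lambda\cdot(\deg\rho)^2$. The self-dual measure gives $\Lambda$ the volume $[\Lambda^\vee:\Lambda]^{-1/2}$. So $\vol(X)=(\deg\lambda)^{-1/2}$, and the claim follows from Theorem \ref{thm:poisson}.
\end{proof}

\subsection{Signature $(n-1,1)$}

Let $F/F_0$ be an unramified quadratic extension of $p$-adic fields, with $p$ odd as in \cite[\S9]{LMZ}, and let $q$ be the residue cardinality of $F_0$. Let $\mcN^{[t]}=\mcN^{[t]}_{(n-1,1)}$ be the basic Rapoport--Zink space of strict $O_{F_0}$-modules of signature $(n-1,1)$ with a polarization of type $t$. It carries Cartier divisors $\mcZ(x)$ and $\mcY(x)$ for $x\neq0$.

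\begin{cor}\label{cor:strict}
Let $S\to\mcN^{[t]}$ be a morphism from a smooth $k$-variety. For every $y\neq0$,
\[
\int_\mbV\mcO(\mcZ(x))|_S\ \psi_F((x,y))\,dx=-q^{-t}\,\mcO(\mcY(y))|_S\qquad\text{in }\operatorname{Pic}(S)\otimes\mbC.
\]
In particular, for every proper $1$-cycle $D$ on $\mcN^{[t]}_\red$, the Fourier transform of $x\mapsto(D\cdot\mcZ(x))$ is $y\mapsto-q^{-t}(D\cdot\mcY(y))$.
\end{cor}

\begin{proof}
We use the comparison theorem of \cite{LMZ}, which allows any CM type $A\cup\{\phi_0\}$ of $F$. Conjugation acts freely on the embeddings of the residue field of $F$ into $k$. So we can choose a CM type that is the full preimage of a set of such embeddings. By \cite[Theorem 1.5 and \S8.2]{LMZ}, after a finite base change, $\mcN^{[t]}$ is isomorphic to a moduli space $\mcN_A^{[t]}$ of $p$-divisible groups, compatibly with the hermitian spaces and with both kinds of divisors. For our choice of $A$, the Lie algebra of the rank one object $\mbE_A$ is projective over $O\otimes k$. The universal object has $d=1$ and $\deg\lambda=q^{2t}$. Now apply Theorem \ref{thm:unitary} and Proposition \ref{prop:gysin}. For the last statement, let $S$ run through the normalizations of the components of $D$.
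\end{proof}

\begin{ex}
Let $n=3$ and $t=0$, and let $D$ be the Fermat curve attached to a vertex lattice $\Lambda$ of type $3$. By \cite[\S6]{LZ}, the number $(D\cdot\mcZ(x))$ is $1-q^2$ on $\Lambda$, is $1$ on the $(q^3+1)(q^2-1)$ non-zero isotropic cosets in $\Lambda^\vee/\Lambda$, and is zero elsewhere. Its integral is
\[
q^{-3}\big(1-q^2+(q^3+1)(q^2-1)\big)=q^2-1,
\]
which is the negative of its value near $0$, in agreement with the corollary.
\end{ex}

\subsection{The Weil representation}

We again allow any signature and any $p$. Let $G_r=\mathrm U(r,r)$ over $O_{F_0}$. Consider the Weil representation $\omega$ of $G_r(F_0)$ on the Schwartz space $\mcS(\mbV^r)$, for $\psi$ and an unramified splitting character \cite{Kud}. Write $T(\underline x)$ for the Gram matrix of $\underline x$. For $a\in\GL_r(O)$, a hermitian matrix $b$ and $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, we have
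\[
\omega(m(a))\varphi(\underline x)=\varphi(\underline xa),\qquad\omega(n(b))\varphi(\underline x)=\psi(\tr bT(\underline x))\varphi(\underline x),\qquad\omega(w)\varphi=\pm\wh\varphi,
\]
where the sign is a Weil index. Let $\mathbf Z_r,\mathbf Y_r\in\mcS(\mbV^r)\otimes A^{rd}(S)$ be the functions $\underline x\mapsto[\mcZ(\underline x)]$ and $\underline x\mapsto[\mcY(\underline x)]$.

\begin{cor}\label{cor:spherical}
If $\lambda$ is principal, then $\mathbf Z_r$ is invariant under $G_r(O_{F_0})$.
\end{cor}

\begin{proof}
The class $[\mcZ(\underline x)]$ is the pullback of the zero section of $U^r$ along $(s_{x_1},\dots,s_{x_r})$. The group $\GL_r(O)$ acts on $U^r$ by automorphisms that fix the zero section. So $\mathbf Z_r$ is invariant under the $m(a)$. (This is the analogue of Howard's linear invariance \cite{How}.) If $\bigcap_i\mcZ(x_i)$ is non-empty, then $T(\underline x)$ is integral. So $\mathbf Z_r$ is invariant under $n(b)$ for integral $b$.

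Since $\mathbf Y_r=\mathbf Z_r$, Theorem \ref{thm:unitary} gives $\omega(w)\mathbf Z_r=\varepsilon\mathbf Z_r$ with $\varepsilon=\pm1$. The relation $(w\,n(1))^3=1$ forces $\varepsilon=1$ unless $\mathbf Z_r=0$. The elements considered generate $G_r(O_{F_0})$.
\end{proof}

\begin{cor}\label{cor:moving}
Assume that $F$ is a field, that $\lambda$ is principal and that $d>0$. Then every class $[\mcZ(\underline x)]$ with $\underline x\in\mbV^r$ is a linear combination of classes $[\mcZ(\underline u)]$, where $u_1,\dots,u_r$ are pairwise orthogonal and of unit norm.
\end{cor}

\begin{proof}
For $r=1$ we use the uncertainty principle, as in \cite{LZ}. Let $\mu$ be a linear form on $A^d(S)$ that kills $[\mcZ(u)]$ for all $u$ of unit norm, and put $\varphi=\mu\circ\mathbf Z_1$. Let $\pi$ be a uniformizer of $F_0$. Then $\varphi$ is supported on vectors with $(x,x)\in\pi O_{F_0}$, and $\wh\varphi=\pm\varphi$. So $\varphi$ is fixed by the upper and lower unipotent matrices with entry in $\pi^{-1}O_{F_0}$. These generate $\SL_2(F_0)$. Hence $\varphi$ is supported on the isotropic cone, which has empty interior, and $\varphi=0$.

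For $r>1$, we may thus assume that $x_1=u$ has unit norm. The class $[\mcZ(u)]$ has support in $\mcZ(u)$, so its product with any class depends only on the restriction of that class to $\mcZ(u)$. Over $\mcZ(u)$ we have an orthogonal decomposition $X=\mbE\times X'$, where $X'$ is principally polarized and has the same $d$. For $x=au+x'$ with $x'\perp u$, the restriction of $[\mcZ(x)]$ is $1_O(a)\,[\mcZ(x')]$. Now apply induction to $X'$. The scheme $\mcZ(u)$ may be disconnected, but this does no harm, because the constant in Theorem \ref{thm:unitary} is the same on all its components.
\end{proof}

\section{Unitary Shimura varieties}\label{s:global}

Let $E/E_0$ be a CM extension that is unramified at all places above $p$. Let $\mcA_0/k$ be an abelian variety with complex multiplication by $O_E$ and a polarization of degree prime to $p$, such that $\Lie\mcA_0$ is projective over $O_E\otimes k$. Let $S$ be a connected $k$-scheme of finite type, and let $(\mcA,\lambda)$ be a polarized abelian scheme over $S$ with a compatible $O_E$-action. Assume that $\mcA$ is $O_E$-linearly isogenous to $\mcA_0^n\times S$.

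For example, suppose that all places above $p$ are inert. By uniformization \cite[Theorem 6.30]{RZ}, the supersingular locus of a unitary moduli space as in \cite{RSZ}, of any signature and parahoric level, is then covered by the images of finitely many projective varieties $S$ of this kind.

The space $V=\Hom^0_{O_E}(\mcA_0,\mcA)$ is a totally positive definite hermitian space of dimension $n$, and $\mcA[p^\infty]$ is a family with $\mbV=V\otimes\mbQ_p$. For $\phi\in\mcS((V\otimes\mbA_f^p)^r)$, the generating series of special cycles of genus $r$ on $S$ is
\begin{equation}\label{eq:series}
\sum_{\underline x\in V^r}\phi(\underline x)\,[\mcZ(\underline x)]\ \mathsf q^{T(\underline x)},
\end{equation}
where $\mathsf q^T$ is the usual exponential on the hermitian half space. Fix a totally positive additive character of $\mbA_{E_0}/E_0$ and a splitting character, both unramified above $p$. Let $\phi_\infty$ be the Gaussian. For $g\in G_r(\mbA_{E_0})$, put
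\[
\Theta^\mcZ(g,\phi)=\sum_{\underline x\in V^r}\big(\omega(g)(\phi_\infty\otimes\phi\otimes\mathbf Z_r)\big)(\underline x),
\]
and define $\Theta^\mcY$ in the same way from $\mathbf Y_r$. Since $\mathbf Z_r$ is a Schwartz function, $\Theta^\mcZ$ is a theta function. It is thus a holomorphic automorphic form of weight $n$ with values in $A^{rd}(S)$, and \eqref{eq:series} is its Fourier expansion. Our theorem determines its behavior at $p$.

\begin{cor}\label{cor:global}
Let $w_p$ be the element $w$ of $G_r(E_0\otimes\mbQ_p)$, and let $\deg_p\lambda$ be the $p$-part of the degree of $\lambda$. There is a sign, independent of $g$ and $\phi$, such that
\[
\Theta^\mcZ(gw_p,\phi)=\pm(\deg_p\lambda)^{-r/2}\,\Theta^\mcY(g,\phi).
\]
If $\deg\lambda$ is prime to $p$, then $\Theta^\mcZ(\,\cdot\,,\phi)$ is right invariant under $G_r(O_{E_0}\otimes\mbZ_p)$. In that case, \eqref{eq:series} is a hermitian modular form of weight $n$ and of level prime to $p$.
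\end{cor}

\begin{proof}
Right translation by $G_r(E_0\otimes\mbQ_p)$ acts only on the factor $\mathbf Z_r$. Apply Theorem \ref{thm:unitary} and Corollary \ref{cor:spherical} with $F_0=E_0\otimes\mbQ_p$.
\end{proof}

\end{document}
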